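\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{df-no-num}{Definition}
\newtheorem{maintheorem}{\bf Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\HH}{{\rm H}}
\newcommand{\KK}{{\rm K}}
\newcommand{\Kbar}{\overline{\rm K}}
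\newcommand{\Sn}{{\rm S}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Irrational motivic zeta functions]{Irrational motivic zeta functions via Brauer groups of symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kapranov's motivic zeta function of a smooth complex projective variety is irrational whenever the Brauer group of the variety is not zero. For rationally connected varieties with this property, and for very general Fano hypersurfaces of index at most two and degree at least four, the symmetric powers have algebraically independent classes in the Grothendieck ring, even modulo the class of the affine line.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Motivic zeta functions}
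Kapranov \cite{Kap} attached to a complex variety $X$ the series
\[\zeta_X(t)=\sum_{n\geq 0}[\Sym^nX]\,t^n\]
with coefficients in the Grothendieck ring of varieties. He showed that it is rational for curves, and asked whether it always is, as happens for the Weil zeta function.

Larsen and Lunts \cite{LL03} found counterexamples. They then proved that a surface has rational zeta function exactly when its Kodaira dimension is negative \cite{LL04}. Litt \cite{Lit} used related ideas to show that the stable birational type of $\Sym^nX$ need not stabilize. Recently Shein \cite{She} proved that, in any dimension $\geq2$, rationality of $\zeta_X$ forces $X$ to have negative Kodaira dimension and no holomorphic forms of positive even degree.

These arguments work modulo the class $\LL$ of the affine line, where $\zeta_X$ becomes a stable birational invariant of the smooth projective variety $X$. They tell the symmetric powers apart by means of holomorphic forms and pluricanonical forms. A rationally connected variety has no such forms, and neither do its symmetric powers. This leaves open the basic case of the problem in higher dimension: \emph{is the zeta function of a rationally connected variety rational modulo $\LL$?}

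\subsection*{Main results}
We answer this question in the negative. The paper has two aims:
\begin{enumerate}
\item \emph{to show that the Brauer group obstructs the rationality of $\zeta_X$}, with no further hypothesis on $X$;
\item \emph{to carry this obstruction along degenerations}, so that it applies to Fano varieties whose own Brauer group is zero.
\end{enumerate}

The first result is Theorem \ref{thm:Br}.

\begin{maintheorem}\label{main:Br}
Let $X$ be a smooth connected complex projective variety with $\Br(X)\neq0$. Then infinitely many of the classes $[\Sym^nX]$ are algebraically independent modulo $\LL$. In particular $\zeta_X(t)$ is not rational, and it remains irrational modulo $\LL$.
\end{maintheorem}

The proof produces a homomorphism from the Grothendieck ring to a field under which $\zeta_X$ is not even algebraic. So $\zeta_X$ is irrational in each of the senses considered in \cite{LL04}. For many varieties there is no relation at all among its coefficients.

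\begin{df-no-num}
A variety $X$ is \emph{free} if the classes $[\Sym^nX]$, $n\geq 1$, are algebraically independent over $\ZZ$ modulo $\LL$.
\end{df-no-num}

For $X$ smooth, connected and projective, this means that the products $\prod_i\Sym^{n_i}X$ attached to different partitions $(n_i)$ are never stably birational (Corollary \ref{cor:absolute}). The second result combines Theorems \ref{thm:free} and \ref{thm:hyp}.

\begin{maintheorem}\label{main:free}
The following complex varieties are free.
\begin{enumerate}
\item Every smooth projective rationally connected variety with non-zero Brauer group.
\item A very general quartic double solid.
\item A very general hypersurface of degree $d$ in $\PP^N$, for $N\geq4$ and $d\geq\max(4,N-1)$.
\end{enumerate}
\end{maintheorem}

Part (1) applies to the unirational threefolds of Artin and Mumford \cite{AM}, and to smooth models of Saltman's linear quotients \cite{Sal}. Part (3) includes quartic threefolds, and gives Fano examples in every dimension $\geq3$. Three is the least possible dimension, since rationally connected surfaces are rational. As far as we know, no rationally connected complex variety was previously shown to have irrational zeta function modulo $\LL$.

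The Brauer group alone does not distinguish the symmetric powers of a rationally connected variety, because it is the same for all of them. What changes with $n$ is the \emph{index} of a given class. We use the topological index of Antieau and Williams \cite{AW}, which is a stable birational invariant and is exactly multiplicative on products. Counting Brauer classes according to their index gives a new motivic measure. The passage from a multiplicative polynomial invariant to a measure follows \cite{LL03}. Unramified Brauer groups of symmetric powers have been computed by Liang, Liu and Zhang \cite{LLZ}; we prove directly the topological statements that we need. Symmetric powers also appear in connection with higher Brauer invariants in \cite{HB}.

To evaluate a measure on $\Sym^nX$ one has to compare its class with the class of a resolution. Esser and Scavia \cite{ES} studied this problem, and Shein \cite{She} proved that the two classes agree modulo $\LL$. We prove a version of that statement for degenerating families (Theorem \ref{thm:Lrat}). It shows that the specialization method of Nicaise--Shinder \cite{NS} and Kontsevich--Tschinkel \cite{KT} is compatible with symmetric powers. The degenerations to which we apply it are those of Voisin \cite{Voi} and of Nicaise and Ottem \cite{NO}.

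\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects facts on the Grothendieck ring, on $\LL$-rational singularities and on twisted $\KK$-theory.

In Section \ref{sec:measure} we construct the measure. In Section \ref{sec:Brsym} we study Brauer classes on symmetric powers and the growth of their indices.

Section \ref{sec:sing} deals with the singularities of relative symmetric powers. It is independent of the two previous sections.

Section \ref{sec:zeta} proves Main Theorem \ref{main:Br} and the first part of Main Theorem \ref{main:free}. The other two parts are obtained by specialization in Section \ref{sec:hyp}.

\subsection*{Notation}
All fields have characteristic zero, and the base field is $\CC$ unless another one is named. A variety is a reduced quasi-projective scheme, possibly reducible. A resolution is a projective birational morphism from a smooth variety. A \emph{point} may take values in any field.

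We write $\Kbar(F)$ for the Grothendieck ring of $F$-varieties modulo $\LL$, and $\equiv$ for equality in this ring. Weil restriction is denoted by ${\rm R}_{E/F}$.

The letter $\ell$ stands for a prime, and $A_\ell$ is the $\ell$-torsion of an abelian group $A$. Cohomology with constant coefficients is singular cohomology. The Bockstein homomorphism
\[\beta:\HH^2(Y,\Fl)\longrightarrow\HH^3(Y,\ZZ)_\ell\]
is surjective, and it kills the classes of divisors. For $b\in\HH^3(Y,\ZZ)$ and $b'\in\HH^3(Y',\ZZ)$, the sum of their pullbacks to $Y\times Y'$ is written $b\boxplus b'$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Grothendieck ring modulo $\LL$}
Let ${\rm SB}$ be the monoid of stable birational classes of smooth connected complex projective varieties.

\begin{thm}[Larsen, Lunts \cite{LL03}]\label{thm:LL}
There is a ring isomorphism $\Kbar(\CC)\simeq\ZZ[{\rm SB}]$ which sends a smooth connected projective variety to its stable birational class.
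\end{thm}

We will use the following standard fact repeatedly.

\begin{lm}\label{lm:fibres}
Let $f:Y'\to Y$ be a morphism of $F$-varieties.
\begin{enumerate}
\item If $f$ is bijective on points with values in every field, then $[Y']=[Y]$.
\item If $m\in\ZZ$ and $[f^{-1}(y)]\equiv m$ in $\Kbar(\kappa(y))$ for every $y\in Y$, then $[Y']\equiv m[Y]$.
\end{enumerate}
Both statements already hold in the Grothendieck ring of varieties over $Y$.
\end{lm}
\begin{proof}
In (1) the reduced fibre over $y$ is $\Spec\kappa(y)$. In both cases, the identity over a generic point of $Y$ involves finitely many varieties and scissor relations. It therefore spreads out to an open subset, and we conclude by noetherian induction.
\end{proof}

The $F$-points of $\Sym^nZ$ are the effective zero-cycles of degree $n$ on $Z$. Let $z=\sum m_iz_i$ be such a cycle. A cycle on $Z\times\bA^1$ lying over $z$ is given by monic polynomials of degrees $m_i$ with coefficients in the fields $\kappa(z_i)$. So there is a morphism
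\begin{equation}\label{eq:Totaro}
\bA^n\longrightarrow\big(\text{fibre of }\Sym^n(Z\times\bA^1)\to\Sym^nZ\text{ over }z\big)
\end{equation}
which is bijective on points. By Lemma \ref{lm:fibres}, the class of $\Sym^n(Z\times\bA^1)$ over $\Sym^nZ$ is divisible by $\LL$ for $n\geq1$. This observation is due to Totaro, see \cite{Got}.

\begin{lm}\label{lm:Weil}
Let $E/F$ be a finite extension and $Z$ an $E$-variety. The class of ${\rm R}_{E/F}\Sym^mZ$ in $\Kbar(F)$ depends only on the class of $Z$ in $\Kbar(E)$.
\end{lm}
\begin{proof}
Let $M_n=\Sym^n_F(\Spec E)$. Let $A$ be the product, over $n\geq0$, of the Grothendieck groups of varieties over $M_n$ modulo $\LL$. Addition of cycles makes $A$ a commutative ring.

Regard $Z$ as an $F$-variety, and let $\xi_Z\in A$ have components $[\Sym^n_FZ\to M_n]$. This element is invertible, as its constant term is $1$. By Lemma \ref{lm:fibres}(1) we have $\xi_Z=\xi_{Z'}\,\xi_{Z\smallsetminus Z'}$ for $Z'\subset Z$ closed, and by \eqref{eq:Totaro} we have $\xi_{Z\times\bA^1}=1$. Hence $\xi$ defines a homomorphism $\Kbar(E)\to A^\times$. The variety in the statement is the fibre of $\xi_Z$ over the cycle $m[\Spec E]$.
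\end{proof}

Taking $E=F=\CC$ in the proof, we get a series $\zeta_a(t)\in1+t\,\Kbar(\CC)[[t]]$ for every $a\in\Kbar(\CC)$, with $\zeta_{a+a'}=\zeta_a\zeta_{a'}$. We call $a$ \emph{free} if the coefficients of $t,t^2,\ldots$ in $\zeta_a$ are algebraically independent.

\begin{rmk}\label{rmk:triangular}
Inverting a series with constant term $1$, or multiplying it by a power of $1-t$, changes its coefficients by an invertible triangular substitution. So these operations preserve algebraic independence of the coefficients. In particular, if $a$ is free then so is $\pm a+m$ for every integer $m$.
\end{rmk}

\subsection{$\LL$-rational singularities}
The following notion is due to Nicaise and Shinder \cite[Sec. 4.2]{NS}.

\begin{df}
Let $\pi:\widetilde Y\to Y$ be a resolution. A point $y\in Y(E)$ is \emph{$\LL$-rational} if $[\pi^{-1}(y)]\equiv1$ in $\Kbar(E)$. If this holds at all points, $Y$ has \emph{$\LL$-rational singularities}.
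\end{df}

By weak factorization \cite{AKMW}, the condition does not depend on $\pi$. Resolutions pull back along smooth morphisms. So if $g$ is smooth, an $E$-point $y$ is $\LL$-rational if and only if the $E$-point $g(y)$ is. If $Y$ has $\LL$-rational singularities, Lemma \ref{lm:fibres} gives
\begin{equation}\label{eq:sub}
[\pi^{-1}(Z)]\equiv[Z]\quad\text{for every subvariety }Z\subset Y.
\end{equation}

By a \emph{cone} we mean the spectrum of a finitely generated graded domain $\bigoplus_{i\geq0}A_i$ with $A_0=F$.

\begin{lm}\label{lm:cone}
Let $C$ be a cone of positive dimension, with vertex $o$. If $C\smallsetminus\{o\}$ has $\LL$-rational singularities and $[C]\equiv0$, then $o$ is $\LL$-rational.
\end{lm}
\begin{proof}
Let $\pi:\widetilde C\to C$ be a $\Gm$-equivariant resolution. As $\pi$ is proper, $\lim_{\lambda\to0}\lambda x$ exists for all $x\in\widetilde C$. By the Bia{\l}ynicki-Birula decomposition \cite{BB,Hes}, $\widetilde C$ is the disjoint union of affine space bundles over the components of the fixed locus. The rank of each bundle is the number of positive weights in the normal bundle of the component.

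Suppose that one of these ranks is zero. The decomposition for the inverse action then shows that a general point of $\widetilde C$ has a limit for $\lambda\to\infty$. This is impossible, because in $C$ only the vertex has such a limit.

Thus $[\widetilde C]\equiv0$. On the other hand $[\widetilde C]\equiv[C]-1+[\pi^{-1}(o)]$, so $[\pi^{-1}(o)]\equiv 1$.
\end{proof}

\subsection{The topological index}
Let $Y$ be a smooth connected projective variety and $b\in\HH^3(Y,\ZZ)$ a torsion class. Let $\KK^*(Y,b)$ be the topological $\KK$-theory of $Y(\CC)$ twisted by $b$ \cite{AS}. Restriction to a point gives a rank homomorphism $\KK^0(Y,b)\to\ZZ$. Its image is not zero, and its positive generator is the \emph{topological index} $\ind(b)$ of \cite{AW}.

\begin{prop}\label{prop:index}
Let $Y,Y'$ be smooth connected projective varieties, carrying torsion classes $b,b'$ of degree three.
\begin{enumerate}
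\item The order of $b$ divides $\ind(b)$, and $\ind(0)=1$.
\item For every morphism $f:Y'\to Y$, the index $\ind(f^*b)$ divides $\ind(b)$.
\item If $f$ is dominant and generically finite, then $\ind(b)$ divides $\deg(f)\ind(f^*b)$. In particular birational morphisms preserve the index.
\item $\ind(b\boxplus b')=\ind(b)\ind(b')$.
\end{enumerate}
\end{prop}
\begin{proof}
Statement (1) is in \cite{AW}, and (2) holds because pullback preserves the rank.

A holomorphic map of compact complex manifolds is $\KK$-oriented. So in (3) there is a pushforward $\KK^0(Y',f^*b)\to\KK^0(Y,b)$, compatible with restriction to open subsets of $Y$ \cite{CW}. Over a small ball on which $f$ is a trivial covering, it is the sum over the sheets. Hence it multiplies the rank by $\deg(f)$.

For (4) we apply the K\"unneth theorem \cite[Thm. 23.1.3]{Bla} to the continuous trace algebras defined by $b$ and $b'$. It says that
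\[\KK^*(Y,b)\otimes\KK^*(Y',b')\longrightarrow\KK^*(Y\times Y',b\boxplus b')\]
is split injective, and that its cokernel is a ${\rm Tor}$ group. The rank vanishes on torsion elements and on $\KK^1\otimes\KK^1$, and it is multiplicative on $\KK^0\otimes\KK^0$.
\end{proof}

\section{A motivic measure from the Brauer group}\label{sec:measure}

Let $Y$ be a smooth connected projective variety. Recall that $\Br(Y)$ is an extension of the torsion subgroup of $\HH^3(Y,\ZZ)$ by a divisible group, and that the latter vanishes if and only if $\HH^2(Y,\OO_Y)=0$ \cite{Gro}.

Fix a prime $\ell$, and write $e(b)$ for the $\ell$-adic valuation of $\ind(b)$. The Brauer group of a product may contain classes that come from the fundamental groups of the two factors. We remove them by passing to a cover.

\begin{df}
Let $Y^\sharp\to Y$ be the connected \'etale cover defined by $\pi_1(Y)\to\HH_1(Y,\Fl)$. Let $B(Y)$ be the image of $\HH^3(Y,\ZZ)_\ell$ in $\HH^3(Y^\sharp,\ZZ)$. The \emph{index polynomial} of $Y$ is
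\[P_Y(u)=\sum_{b\in B(Y)}u^{e(b)}.\]
\end{df}

By Proposition \ref{prop:index}(1), its constant term is $1$.

\begin{prop}\label{prop:P}
We have $P_{Y\times Y'}=P_YP_{Y'}$, and $P_Y$ depends only on the stable birational class of $Y$.
\end{prop}
\begin{proof}
We have $(Y\times Y')^\sharp=Y^\sharp\times Y'^\sharp$. The K\"unneth summand $\HH^1\otimes\HH^1$ of $\HH^2(Y\times Y',\Fl)$ pulls back to zero on this cover. Applying $\beta$, we see that $\boxplus$ maps $B(Y)\times B(Y')$ onto $B(Y\times Y')$. Restriction to the factors shows that this map is injective. The first claim now follows from Proposition \ref{prop:index}(4).

Let $Y'\to Y$ be a blow-up with smooth centre. It is an isomorphism on fundamental groups, so it lifts to a birational morphism $Y'^\sharp\to Y^\sharp$. Pullback along this lift is injective and preserves the index. The group $\HH^2(Y',\Fl)$ is generated by $\HH^2(Y,\Fl)$ and by classes of divisors, so $B(Y)\to B(Y')$ is also surjective. Hence $P_Y=P_{Y'}$. We conclude by weak factorization and the equality $P_{\PP^n}=1$.
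\end{proof}

Let $\Pi\subset\QQ(u)^\times$ be the group of rational functions with value $1$ at $u=0$. It is free abelian, with a basis of irreducible polynomials, so its group ring $\ZZ[\Pi]$ is a domain. We write $\langle P\rangle$ for the element of $\ZZ[\Pi]$ given by $P\in\Pi$. Theorem \ref{thm:LL} and Proposition \ref{prop:P} give our measure.

\begin{cor}\label{cor:mu}
There is a ring homomorphism $\mu:\Kbar(\CC)\to\ZZ[\Pi]$ with $\mu[Y]=\langle P_Y\rangle$ for every smooth connected projective $Y$.
\end{cor}

Multiplicatively independent elements of $\Pi$ are algebraically independent in $\ZZ[\Pi]$. We have two ways of finding them.

\begin{lm}\label{lm:indep}
Let $P_1,P_2,\ldots$ be elements of $\Pi$.
\begin{enumerate}
\item If the orders of vanishing $\ord(P_n-1)$ at $u=0$ are finite and strictly increasing, then the $P_n$ are multiplicatively independent.
\item If the $P_n$ are polynomials with a bounded number of terms and unbounded degree, then they generate a group of infinite rank.
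\end{enumerate}
\end{lm}
\begin{proof}
In a product $\prod P_n^{m_n}$, let $n$ be the least index with $m_n\neq0$. The first non-constant term of the product is $m_n$ times that of $P_n$. This proves (1).

A polynomial with at most $c$ terms has no non-zero root of multiplicity $\geq c$, by the Vandermonde determinant. If the rank in (2) were finite, the roots of all the $P_n$ would lie in one finite set, and the degrees would be bounded.
\end{proof}

\section{The Brauer group of a symmetric power}\label{sec:Brsym}

In this Section $X$ is a smooth connected projective variety of dimension at least two, and $h_i=\dim\HH^i(X,\Fl)$. Let $F_n\subset X^n$ be the locus of distinct points, and let $U_n=F_n/\Sn_n$. Choose a resolution $X^{(n)}$ of $\Sym^nX$ which is an isomorphism over $U_n$.

The tautological cover of degree $n$ of $U_n$ has a smooth projective model $I$, with morphisms $p:I\to X^{(n)}$ and $q:I\to X$. For a cohomology class $a$ on $X$, with coefficients in $\ZZ$ or $\Fl$, we set
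\[a_n=p_*q^*a.\]
This operation commutes with $\beta$. Over $U_n$ it is the transfer, which sums $a$ over the $n$ points.

We will use the following consequence of purity. If a class in $\HH^2(Y,\Fl)$, with $Y$ smooth, vanishes on a dense Zariski open subset, then it is a combination of classes of divisors. In particular it is killed by $\beta$.

\begin{lm}\label{lm:growth}
For $b\in\HH^3(X,\ZZ)_\ell$ we have $e(b_{n+1})\geq e(b_n)+e(b)$. In particular $e(b_n)\geq n$ if $b\neq0$.
\end{lm}
\begin{proof}
Write $b=\beta(a)$. Resolve the addition map to get a smooth projective $Z$, a birational morphism $f:Z\to X^{(n)}\times X$ and a morphism $g:Z\to X^{(n+1)}$. Over a dense open subset of $Z$, the pullback of the cover of degree $n+1$ is the disjoint union of the cover of degree $n$ and of one sheet. So $g^*a_{n+1}$ agrees there with the sum of the pullbacks of $a_n$ and $a$. Applying $\beta$ we get
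\[g^*b_{n+1}=f^*(b_n\boxplus b).\]
By Proposition \ref{prop:index}, the index of the right hand side is $\ind(b_n)\ind(b)$, and it divides $\ind(b_{n+1})$.
\end{proof}

While the indices grow, the number of classes stays bounded.

\begin{lm}\label{lm:bounded}
For all $n$ we have
\[\dim\HH^1(X^{(n)},\Fl)\leq1+h_1,\qquad\dim\HH^3(X^{(n)},\ZZ)_\ell\leq2+h_1+h_1^2+h_2.\]
\end{lm}
\begin{proof}
The first group injects into $\HH^1(U_n,\Fl)$. By the consequence of purity above, the second is a subquotient of $\HH^2(U_n,\Fl)$. Consider the spectral sequence
\begin{equation}\label{eq:HS}
E_2^{ij}=\HH^i(\Sn_n,\HH^j(F_n,\Fl))\Rightarrow\HH^{i+j}(U_n,\Fl).
\end{equation}
The complement of $F_n$ has codimension at least two, so $\HH^j(F_n,\Fl)=\HH^j(X^n,\Fl)$ for $j\leq2$. The terms $E_2^{10}$ and $E_2^{20}$ have dimension at most $1$ and $2$. By the K\"unneth formula and Shapiro's lemma,
\[E_2^{i1}=\HH^i(\Sn_{n-1},\Fl)\otimes\HH^1(X,\Fl),\]
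which has dimension at most $h_1$ for $i=0,1$. Finally, an invariant class in $\HH^2(X^n,\Fl)$ is determined by its components in $\HH^2$ of the first factor and in $\HH^1\otimes\HH^1$ of the first two. So $\dim E_2^{02}\leq h_2+h_1^2$.
\end{proof}

When $h_1=0$ we can determine the group exactly; compare \cite{LLZ}. The only classes to be excluded come from ${\rm B}\Sn_n$. Its Brauer group $\HH^2(\Sn_n,\CC^\times)$ vanishes for $n\leq3$ and has order two for $n\geq4$. Its generator is the cohomological invariant of degree two of \'etale algebras, which takes the value $(v_1,v_2)\in\Br(F)$ on $F(\sqrt{v_1})\times F(\sqrt{v_2})\times F^{n-4}$; see \cite[Sec. 25]{GMS} and \cite{DLP}.

\begin{prop}\label{prop:exact}
If $\HH^1(X,\Fl)=0$, then $\HH^1(X^{(n)},\Fl)=0$, and the map $b\mapsto b_n$ is an isomorphism $\HH^3(X,\ZZ)_\ell\simeq\HH^3(X^{(n)},\ZZ)_\ell$.
\end{prop}
\begin{proof}
Let $\phi_1,\phi_2$ be smooth formal arcs in $X$ with distinct origins.

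By \eqref{eq:HS}, a non-zero class in $\HH^1(X^{(n)},\Fl)$ would restrict to the sign character on $U_n$. Add $n-2$ general constant points to $\phi_1(\sqrt{v_1})+\phi_1(-\sqrt{v_1})$. This gives a $\CC((v_1))$-point of $U_n$ at which the sign character is not trivial. But the point extends to a $\CC[[v_1]]$-point of $X^{(n)}$, a contradiction.

The map $b\mapsto b_n$ is injective by Lemma \ref{lm:growth}. To prove that it is surjective, let $c\in\HH^2(X^{(n)},\Fl)$. The pullback of $c$ to $F_n$ is an invariant element of $\HH^2(X^n,\Fl)=\HH^2(X,\Fl)^{\oplus n}$. So it equals the pullback of $a_n$ for some $a\in\HH^2(X,\Fl)$. As $E_2^{11}=0$, the restriction of $c-a_n$ to $U_n$ comes from $\HH^2(\Sn_n,\Fl)$.

Identify $\Fl$ with the group of $\ell$-th roots of unity, and let $\alpha\in\Br(X^{(n)})$ be the image of $c-a_n$. Then $\alpha|_{U_n}$ is the pullback of some $\gamma\in\Br({\rm B}\Sn_n)$. Suppose $\gamma\neq0$, and let $F=\CC((v_1))((v_2))$. Add $n-4$ general constant points to the four points $\phi_i(\pm\sqrt{v_i})$. We get an $F$-point of $U_n$ at which $\alpha$ takes the value $(v_1,v_2)\neq0$. This point extends to a point of $X^{(n)}$ with values in $\CC((v_1))[[v_2]]$, a ring with trivial Brauer group. This is a contradiction.

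So $\gamma=0$, and therefore $\alpha=0$. By the Kummer sequence $c-a_n$ is the class of a divisor, and $\beta(c)=\beta(a)_n$.
\end{proof}

\section{The singularities of relative symmetric powers}\label{sec:sing}

In this Section the base field $F$ is arbitrary. We first describe the singularities that we allow in a family.

\begin{df}
A \emph{model} is one of the following varieties $N$ over the affine line with coordinate $\tau$, where $e\geq1$:
\begin{itemize}
\item[(0)] the affine line itself;
\item[(I)] $x_1\cdots x_r=\tau^e$, with $r\geq2$;
\item[(II)] $x_1\cdots x_r=\tau^ey$, with $r\geq2$;
\item[(III)] $x_1x_2+x_3^2+\cdots+x_r^2=\tau^{2e}$, with $r\geq3$.
\end{itemize}
We write $N_0$ and $N_1$ for the fibres over $0$ and $1$.
\end{df}

\begin{lm}\label{lm:models}
A model $N$ is flat over $\bA^1$, and $N_1$ is smooth and geometrically integral. Moreover:
\begin{enumerate}
\item for every sufficiently divisible $w$, the model is a cone in which $\tau$ has degree $w$;
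\item over $\Gm$ the model is isomorphic to $N_1\times\Gm$;
\item $[N_0]\equiv[N_1]$.
\end{enumerate}
\end{lm}
\begin{proof}
The equations are weighted homogeneous with positive weights, which gives (1). For (2), rescale $x_1$ in types (I) and (II), and all the $x_i$ in type (III).

In type (I) we have $[N_0]=\LL^r-(\LL-1)^r$ and $[N_1]=(\LL-1)^{r-1}$. In type (II) both fibres have a factor $\bA^1$. In type (III) the locus $x_1\neq0$ of either fibre is $\Gm\times\bA^{r-2}$, and the locus $x_1=0$ has a factor $\bA^1$. This proves (3).
\end{proof}

\begin{df}
Let $S$ be a smooth curve and $\Xcal\to S$ a morphism of varieties. Let $x\in\Xcal(E)$, and let $\tau$ be a local parameter of $S_E$ at the image of $x$. A \emph{chart of type $(N,c)$} at $x$ is an $E$-variety $U$ with a rational point $x'$, together with \'etale maps
\[(\Xcal_E,x)\longleftarrow(U,x')\longrightarrow((N\times\bA^c)_E,0)\]
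which are compatible with $\tau$. Here $N$ is a model, and we require $c\geq1$ if $N$ has type (0). The family is \emph{admissible} if there is a chart at every point.
\end{df}

Multiplying $\tau$ by a unit does not matter, as the unit can be absorbed in the coordinates $x_i$. For the same reason admissibility is preserved by a non-constant base change $S'\to S$, which only changes the exponents $e$.

\begin{lm}\label{lm:nearby}
Let $N$ be a model of type {\rm (I)}, {\rm (II)} or {\rm (III)}. Then $N\times\bA^c$ is admissible. Every point whose component in $N$ is not the origin has a chart of type $(N',c')$ with $c'>c$.
\end{lm}
\begin{proof}
Above the origin of $N$ a translation gives a chart. At a point where the family is smooth we have $c'=c+\dim N_1$. This settles type (III).

In types (I) and (II) there remain the points where $\tau$ and exactly $r'\geq2$ of the $x_i$ vanish. Absorb the non-vanishing $x_i$, and $y$ if it does not vanish, into one of the vanishing $x_i$. The absorbed coordinates become free coordinates, and there is at least one of them.
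\end{proof}

\begin{thm}\label{thm:Lrat}
If $\Xcal\to S$ is admissible, then the relative symmetric power $\Sym^n_S\Xcal$ has $\LL$-rational singularities.
\end{thm}
\begin{proof}
After extending the base field, it suffices to treat an $F$-point $z=\sum m_jz_j$. Here the $z_j$ are distinct closed points of a fibre, with residue fields $E_j$. Choose a local parameter $\tau$ over $F$, and a chart $U_j$ of type $(N_j,c_j)$ at each $z_j$.

\emph{Step 1: reduction to a cone.} Consider the $F$-varieties
\[U=\coprod_jU_j,\qquad\Xcal'=\coprod_j(N_j\times\bA^{c_j})_{E_j}.\]
The second one is admissible over $\bA^1$, by Lemma \ref{lm:nearby}. The marked points of the charts lift $z$ to a cycle on $U$. The \'etale maps from $U$ to $\Xcal$ and to $\Xcal'$ are injective on the geometric support of this cycle. So the induced maps of relative symmetric powers are \'etale there. We may therefore assume that $\Xcal=\Xcal'$ and that the $z_j$ are the origins.

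Let $Y\subset\Sym^n_{\bA^1}\Xcal'$ be the open and closed locus of cycles that have degree $m_j$ on each geometric component of the $j$-th piece. Let $Y'\subset Y$ be the locus where, on each geometric component, the barycentre of the coordinates in $\bA^{c_j}$ is zero. Translations give
\[Y\simeq Y'\times\bA^\rho,\qquad\rho=\sum_jc_j[E_j:F].\]
If all the $N_j$ have type (0), then $Y'=C\times\bA^1$, where $C$ is the fibre over $\tau=0$, and we put $\varepsilon=1$. Otherwise we put $C=Y'$ and $\varepsilon=0$.

The scheme $Y'$ is flat over $\bA^1$ with geometrically integral generic fibre. By Lemma \ref{lm:models}(1), $C$ is thus a cone, with vertex $z$ and dimension
\[\delta=\dim Y-\rho-\varepsilon.\]
We have to show that the vertex is $\LL$-rational. We use induction on $\delta$, for all fields, families, points and choices of charts at once. If $\delta=0$ there is nothing to prove. For $\delta>0$ we verify the two hypotheses of Lemma \ref{lm:cone}.

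\emph{Step 2: the other points of $C$.} Let $z'$ be a point of $C$ different from the vertex, viewed as a point of $Y$. Choose charts along its support as in Lemma \ref{lm:nearby}, and let $\rho',\varepsilon'$ be the resulting numbers. Note that $\rho'$ is the sum of the numbers $c$ over the distinct geometric points of $z'$. Clearly $\varepsilon'\geq\varepsilon$, and each geometric component of the $j$-th piece contributes at least $c_j$ to $\rho'$.

As $z'$ is not the vertex, there are two possibilities. The first is that some point of $z'$ has a non-zero component in a model $N_j$ which is not of type (0). The second is that $z'$ has two distinct points on a geometric component with $c_j\geq1$. In both cases $\rho'>\rho$, so $z'$ is $\LL$-rational by induction.

\emph{Step 3: the class of $C$.} Suppose first that $m_j\geq2$ and $c_j\geq1$ for some $j$. This always happens when $\varepsilon=1$, because $\delta>0$. Consider the projection of $C$ which forgets the last coordinate of $\bA^{c_j}$. In the description \eqref{eq:Totaro} by monic polynomials, the vanishing of the barycentre is a non-trivial linear condition. So every fibre of the projection has the class of an affine space of dimension $(m_j-1)[E_j:F]>0$. Hence $[C]\equiv0$.

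In the remaining case $\varepsilon=0$, and for each $j$ we have $m_j=1$ or $c_j=0$. The fibre of $C$ over $\tau=0$ or $\tau=1$ is then
\[C_\tau=\prod_j{\rm R}_{E_j/F}\Sym^{m_j}\big((N_{j})_\tau\big)_{E_j}.\]
Lemmas \ref{lm:models}(3) and \ref{lm:Weil} give $[C_0]\equiv[C_1]$. By Lemma \ref{lm:models}(2),
\[[C]=[C_0]+(\LL-1)[C_1]\equiv0.\qedhere\]
\end{proof}

For a constant family we recover the result of Shein mentioned in the Introduction.

\begin{cor}\label{cor:absolute}
Let $X$ be a smooth connected complex projective variety. Then the isomorphism of Theorem \ref{thm:LL} sends $[\Sym^nX]$ to the stable birational class of $\Sym^nX$.
\end{cor}
\begin{proof}
We may assume that $\dim X\geq1$. Apply Theorem \ref{thm:Lrat} to $X\times\bA^1\to\bA^1$, and then use \eqref{eq:sub}.
\end{proof}

\section{The zeta function of a variety with non-zero Brauer group}\label{sec:zeta}

We can now evaluate the measure of Section \ref{sec:measure} on a zeta function. Write $P_n$ for the index polynomial of $X^{(n)}$. By Corollary \ref{cor:absolute},
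\[\mu(\zeta_X)=1+\sum_{n\geq1}\langle P_n\rangle\,t^n.\]

\begin{thm}\label{thm:free}
Let $X$ be a smooth connected projective variety of dimension at least two, with $\HH^1(X,\Fl)=0$.
\begin{enumerate}
\item If $\HH^3(X,\ZZ)_\ell=0$, then $\mu(\zeta_X)=(1-t)^{-1}$.
\item If $\HH^3(X,\ZZ)_\ell\neq0$, then the elements $\mu[\Sym^nX]$, $n\geq1$, are algebraically independent.
\end{enumerate}
In particular, a smooth projective rationally connected variety with non-zero Brauer group is free.
\end{thm}
\begin{proof}
By Proposition \ref{prop:exact} the cover of $X^{(n)}$ used to define $P_n$ is trivial, and
\[P_n=\sum_{b\in\HH^3(X,\ZZ)_\ell}u^{e(b_n)}.\]
This gives (1). In case (2) we have $\ord(P_n-1)=\min_{b\neq0}e(b_n)$, which is strictly increasing by Lemma \ref{lm:growth}. So Lemma \ref{lm:indep}(1) applies.

A smooth projective rationally connected variety is simply connected, and its Brauer group is the torsion subgroup of $\HH^3(X,\ZZ)$. Hence (2) applies to it for some $\ell$.
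\end{proof}

\begin{thm}\label{thm:Br}
Let $X$ be a smooth connected projective variety with $\Br(X)\neq0$. There is a ring homomorphism from $\Kbar(\CC)$ to a field of characteristic zero under which infinitely many of the classes $[\Sym^nX]$ are algebraically independent. The image of $\zeta_X(t)$ is neither rational nor algebraic.
\end{thm}
\begin{proof}
Note that $\dim X\geq2$. The field will be the fraction field of $\ZZ[\Pi]$. The coefficients of an algebraic power series are algebraic over a finitely generated field, so the second claim follows from the first.

Assume that $\HH^3(X,\ZZ)$ contains an element $b$ of prime order $\ell$. By Lemma \ref{lm:bounded}, the number of terms of $P_n$ is bounded, and the cover of $X^{(n)}$ used to define $P_n$ has degree dividing $\ell^{1+h_1}$. Lemma \ref{lm:growth} and Proposition \ref{prop:index}(3) give
\[\deg P_n\geq e(b_n)-1-h_1\geq n-1-h_1.\]
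By Lemma \ref{lm:indep}(2), the $P_n$ generate a group of infinite rank. So $\mu$ has the required property.

If $\HH^3(X,\ZZ)$ has no torsion, then $\HH^2(X,\OO_X)\neq0$. Here irrationality is already known \cite{She}, and we use the measure of \cite{LL03}. It is defined like $\mu$, with $\sum_i\dim\HH^i(Y,\OO_Y)u^i$ in place of $P_Y$. Let $Q_n$ be this polynomial for $Y=X^{(n)}$.

Quotient singularities are rational, so $\HH^*(X^{(n)},\OO)$ is the $n$-th graded symmetric power of $\HH^*(X,\OO_X)$. Hence $Q_n-Q_{n-1}$ is the Poincar\'e polynomial of the $n$-th graded symmetric power of $\HH^{>0}(X,\OO_X)$. It is not zero, and it is divisible by $u^n$. Lemma \ref{lm:indep}(1) applies to a subsequence of the ratios $Q_n/Q_{n-1}$. So the $Q_n$ also generate a group of infinite rank.
\end{proof}

\section{The zeta function of a very general hypersurface}\label{sec:hyp}

For $a,a'\in\Kbar(\CC)$, write $a\rightsquigarrow a'$ if every polynomial relation over $\ZZ$ among the coefficients of $\zeta_a$ also holds among those of $\zeta_{a'}$. If $a\rightsquigarrow a'$ and $a'$ is free, then $a$ is free.

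\begin{prop}\label{prop:spec}
Let $S$ be a smooth connected complex curve and $0\in S$. Let $\Xcal^1,\ldots,\Xcal^r$ be admissible projective families over $S$ with smooth connected general fibres. For all integers $m_0,\ldots,m_r$ and very general $s\in S$ we have
\[m_0+\sum_im_i[\Xcal^i_s]\ \rightsquigarrow\ m_0+\sum_im_i[\Xcal^i_0].\]
\end{prop}
\begin{proof}
Call \emph{monomial} a fibre product over $S$ of relative symmetric powers of the $\Xcal^i$. It is enough to show that every linear relation modulo $\LL$ among the fibres of monomials at $s$ also holds at $0$. By Theorem \ref{thm:LL} and Corollary \ref{cor:absolute}, such relations are generated by those of the form $[\Ycal_s]\equiv[\Ycal'_s]$, where $\Ycal_s$ and $\Ycal'_s$ are stably birational.

Choose a countable algebraically closed field $k_0\subset\CC$ over which all the families are defined, and take $s\notin S(k_0)$. Then $s$ defines an embedding $k_0(S)\subset\CC$. So a stable birational equivalence between $\Ycal_s$ and $\Ycal'_s$ yields one between the generic fibres, over a finite extension of $\CC(S)$. Admissibility is preserved by base change. We may thus assume that $\Ycal\times\PP^a$ and $\Ycal'\times\PP^{a'}$ are birational over $S$, for some $a,a'$. Let $\Wcal$ be a common resolution.

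A monomial is open and closed in a relative symmetric power of a disjoint union of copies of the $\Xcal^i$. So it has $\LL$-rational singularities by Theorem \ref{thm:Lrat}. Now \eqref{eq:sub} gives
\[[\Ycal_0]\equiv[\Ycal_0\times\PP^a]\equiv[\Wcal_0]\equiv[\Ycal'_0\times\PP^{a'}]\equiv[\Ycal'_0].\qedhere\]
\end{proof}

\begin{cor}\label{cor:general}
Consider a smooth projective family with connected fibres over an open subset of an affine or projective space. If one fibre is free, then so is a very general fibre.
\end{cor}
\begin{proof}
Let the family be defined over a countable algebraically closed field $k_0$. Join the given point by a line to a point which is generic over $k_0$. A very general point of this line is again generic over $k_0$, and its fibre is free by Proposition \ref{prop:spec}. All generic points are conjugate under ${\rm Aut}(\CC/k_0)$, and freeness is invariant under automorphisms of $\CC$.
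\end{proof}

We will use two sources of admissible families.

\begin{lm}\label{lm:pencil}
The following projective families are admissible over a neighbourhood of $0$, and their other fibres there are smooth.
\begin{enumerate}
\item The pencil $\{g=\tau g'\}\subset W\times\bA^1$. Here $W$ is a smooth projective variety of dimension at least two, and $g,g'$ are sections of a line bundle such that $\{g'=0\}$ is smooth and $\{gg'=0\}$ is a reduced simple normal crossing divisor.
\item The pullback, along a double cover ramified over $0$, of a family of threefolds with smooth total space whose fibre over $0$ has only nodes.
\end{enumerate}
\end{lm}
\begin{proof}
In (1), the local equation along the central fibre is $x_1\cdots x_r=\tau$ or $x_1\cdots x_r=\tau y$. In (2), the Morse lemma gives a chart with model of type (III) at each node.
\end{proof}

From now on $\ell=2$. Artin and Mumford \cite{AM} constructed a quartic form $g$ on $\PP^3$ whose zero locus has ten nodes and no other singularity, with the following property. Let $A$ be the double solid branched along $\{g=0\}$, and $\widetilde A$ the blow-up of its nodes. Then $\widetilde A$ is unirational and $\HH^3(\widetilde A,\ZZ)_2\neq0$. The exceptional divisors are quadrics, so $[A]\equiv[\widetilde A]$. By Theorem \ref{thm:free},
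\begin{equation}\label{eq:AM}
\text{the coefficients of $t,t^2,\ldots$ in }\mu(\zeta_A)\text{ are algebraically independent.}
\end{equation}

Smooth double covers behave in the opposite way.

\begin{lm}\label{lm:smooth}
Let $W\to\PP^m$ be a double cover branched along a smooth quartic. Then $\mu(\zeta_W)$ is a power of $1-t$.
\end{lm}
\begin{proof}
For $m=0$ the cover consists of two points. For $m=1$ it is an elliptic curve, whose symmetric powers are projective bundles over it, and $P_W=1$. For $m\geq2$ it is simply connected, and $\HH_2(W,\ZZ)$ has no torsion. Indeed $W$ is a del Pezzo surface if $m=2$, and $\HH_2(W,\ZZ)=\ZZ$ if $m\geq3$, by the Lefschetz theorem for cyclic covers \cite{Cor}. So Theorem \ref{thm:free}(1) applies.
\end{proof}

\begin{thm}\label{thm:hyp}
A very general quartic double solid is free. So is a very general hypersurface of degree $d$ in $\PP^N$, if $N\geq4$ and $d\geq\max(4,N-1)$.
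\end{thm}
\begin{proof}
In both cases it suffices to find one smooth free member, by Corollary \ref{cor:general}. For double solids, take a general pencil of quartics through $g$, and apply Lemma \ref{lm:pencil}(2), Proposition \ref{prop:spec} and \eqref{eq:AM}.

For hypersurfaces we use three successive degenerations. Choose hyperplanes $H_j=\{h_j=0\}$, $1\leq j\leq d-2$, in general position in $\PP^N$, and let $H_J=\bigcap_{j\in J}H_j$. For a quartic form $f$, let $W^f$ be the double cover $y^2+f=0$ of $\PP^N$, and let $W^f_J$ be the preimage of $H_J$. Put
\[a(f)=\sum_{J\cap\{1,2\}\neq\emptyset}(-1)^{|J|+1}[W^f_J].\]
We say that $f$ is \emph{smooth on $H_J$} if it cuts out a smooth hypersurface there. If $H_J$ is a point, this means that $f$ does not vanish at it. Below, families of relative dimension zero only contribute to the constant $m_0$ of Proposition \ref{prop:spec}.

\emph{Step 1: there is a form $f$, smooth on every $H_J$, such that $a(f)$ is free.} Since $1\leq N-3\leq d-2$, we can choose a set $J_0$ with $N-3$ elements and $1\in J_0$. Place the Artin--Mumford quartic $g$ in general position in $H_{J_0}\simeq\PP^3$, and let $f_0$ be a general extension of $g$ to $\PP^N$.

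We claim that $f_0$ is smooth on $H_J$ for all $J\neq J_0$. By Bertini's theorem it suffices to check this along $H_J\cap H_{J_0}$. If $J\not\subset J_0$, then $g$ is already smooth on $H_{J\cup J_0}$. If $J\subsetneq J_0$, only the ten nodes need attention. At these points a general extension has non-zero derivative in a direction of $H_J$ normal to $H_{J_0}$.

By Lemma \ref{lm:smooth}, the series $\mu(\zeta_{a(f_0)})$ is the product of $\mu(\zeta_A)^{\pm1}$ and a power of $1-t$. So $a(f_0)$ is free, by \eqref{eq:AM} and Remark \ref{rmk:triangular}.

Now move $f_0$ in a general pencil. The varieties $W^f_J$ with $J\neq J_0$ form smooth families near $f_0$, and $W^f_{J_0}$ forms a nodal family with smooth total space. By Lemma \ref{lm:pencil}(2) and Proposition \ref{prop:spec}, a very general member $f$ of the pencil satisfies $a(f)\rightsquigarrow a(f_0)$. It is also smooth on every $H_J$.

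\emph{Step 2: from double covers to quartics.} Here we use the degeneration of \cite{NO}. Fix $f$ as in Step 1. For $I\subset\{3,\ldots,d-2\}$, consider the pencil $h_1h_2=\tau y$ on $W^f_I$. Its central fibre is $W^f_{I\cup\{1\}}\cup W^f_{I\cup\{2\}}$. Its fibre over $\tau\neq0$ is isomorphic to $Q_\tau\cap H_I$, where
\[Q_\tau=\{h_1^2h_2^2+\tau^2f=0\}\subset\PP^N.\]
If $\dim H_I\geq2$, the pencil satisfies the hypotheses of Lemma \ref{lm:pencil}(1). If $\dim H_I=1$, its central and general fibres both consist of four points. If $\dim H_I<1$, they are empty. So for very general $\tau$ the divisor
\[D=Q_\tau+H_3+\cdots+H_{d-2}\]
has simple normal crossings, and Proposition \ref{prop:spec} gives
\[\sum_I(-1)^{|I|}[Q_\tau\cap H_I]\rightsquigarrow\sum_I(-1)^{|I|}\big([W^f_{I\cup\{1\}}]+[W^f_{I\cup\{2\}}]-[W^f_{I\cup\{1,2\}}]\big)=a(f).\]
The left hand side differs from $[D]$ by the class of a union of hyperplanes, which is an integer modulo $\LL$. Hence $[D]$ is free.

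\emph{Step 3: smoothing.} The divisor $D$ has degree $d$, and a general pencil through it satisfies the hypotheses of Lemma \ref{lm:pencil}(1). A very general member $X$ of this pencil is smooth, and $[X]\rightsquigarrow[D]$. So $X$ is free.
\end{proof}

\begin{rmk}
Our measure kills $\LL$, so the results say nothing about $\zeta_X$ after $\LL$ is inverted. Nor do they cover cubic hypersurfaces.
\end{rmk}

\end{document}
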